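\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\swapnumbers
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{Proposition}[subsection]{Proposition}
\newtheorem*{Van}{Monod's vanishing theorem}
\newtheorem*{Main}{Main Theorem}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\Emb}{\mathrm{Emb}}

\begin{document}

\title[Bounded cohomology of building lattices]
{Bounded cohomology of lattices\\ on Euclidean buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A lattice on a thick, locally finite Euclidean building of dimension $r$ is shown to have infinite dimensional real bounded cohomology in every degree at least $2r$. No ambient algebraic group is used, so the building may be exotic or reducible, and the lattice need not be uniform.
\end{abstract}

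\maketitle

\section*{Introduction}

Let $X$ be a thick, locally finite Euclidean building of dimension $r\geq1$, not necessarily irreducible. A \emph{lattice on $X$} is a group $\Gamma$ acting on $X$ by automorphisms, possibly permuting types, such that the chamber stabilizers $\Gamma_C$ are finite and
$$
\sum_{C \bmod \Gamma}|\Gamma_C|^{-1}<\infty .
$$
Free groups of finite rank at least two are examples, and so are lattices in semisimple groups over non-archimedean local fields. In dimension two there are also lattices on \emph{exotic} buildings, which do not come from algebraic groups. Some of them are simple Kazhdan groups (\cite{TW}, \cite{LW}). The subject of this paper is the bounded cohomology $H_b^*(\Gamma)$ with trivial real coefficients.

The ordinary real cohomology of $\Gamma$ vanishes above degree $r$, but the dimension of $X$ puts no such limit on bounded cohomology. For a non-abelian free group, $H^2_b$ and $H^3_b$ are infinite dimensional (see \cite{B}, \cite{S}), and the same has recently been proved in all higher degrees (\cite[Theorem B]{J}). For arithmetic lattices of higher rank, the main known result goes in the opposite direction.

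\begin{Van}[\cite{M2}, building on \cite{M1}]
Let $\mathbf G$ be a connected simple group over a global field $k$, anisotropic at all archimedean places, and let $S$ be a finite set of places. Let $\Gamma$ be the group of $S$-integral points and $r=\sum_{v\in S}\operatorname{rank}_{k_v}\mathbf G$. Then $H_b^N(\Gamma)=0$ for $0<N<2r$.
\end{Van}

This leaves open what happens from degree $2r$ on, and it says nothing about exotic lattices. We prove the following (Theorem \ref{main}).

\begin{Main}
For every lattice $\Gamma$ on $X$ and every $N\geq 2r$, the space $H_b^N(\Gamma)$ is infinite dimensional.
\end{Main}

By Monod's theorem, the bound $2r$ cannot be lowered. When $X$ is a regular tree, we recover the theorem of \cite{J} on free groups.

A simple group has no proper quotient from which to pull back classes, and an exotic lattice has no ambient algebraic group to which one could induce. Instead we write words in an auxiliary group $Q$ along tubes in the apartments of $X$. Each letter is encoded by the $\Gamma$-orbit of a large piece of an apartment, and the code is chosen at random. This turns a bounded $n$-cocycle of $Q$ into a bounded $(n+2r-2)$-cocycle of $\Gamma$. As the pieces grow, the operation acquires an approximate left inverse.

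The main outside input is Monod's solution \cite{M2} of the flatmate conjecture of \cite{BuM}. The measure on apartments is the one used in \cite{BCL} and \cite{BFL}. Summing over occurrences of words goes back to Brooks \cite{B}, and is done in higher degree in \cite{FPS}. The idea of a convex splitting comes from \cite{J}. We prove the form of it that we need (Lemma \ref{split}) and claim no novelty for it.

The paper is arranged as follows. Section 1 fixes notation and contains two general lemmas. Section 2 treats random apartments and the random code; its outcome is that a letter cannot be read from half of the piece which encodes it (Proposition \ref{hash}). The cocycles are built in Section 3 (Proposition \ref{cocycle}). In Section 4 we construct the approximate inverse and deduce the main theorem. Section 5 gives examples.

\section{Notation and definitions}

\subsection{The model apartment}

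We realize the Coxeter complex of $X$ as a real vector space $\Sigma$ cut by the walls $\{\alpha=k\}$ ($\alpha\in\Phi$, $k\in\Z$), where $\Phi\subset\Sigma^*$ is a reduced root system. If $X$ is reducible, cells are products of simplices. Let $\alpha_1,\dots,\alpha_r$ be simple roots and $\varpi_1,\dots,\varpi_r$ the dual basis of $\Sigma$. The lattice $\Lambda=\bigoplus\Z\varpi_i$ consists of vertices, and
$$A=\Lambda\rtimes\operatorname{Aut}(\Phi)$$
is the group of all affine transformations permuting the walls. We put
$$
|x|=\max_{\alpha\in\Phi}\alpha(x),\qquad B(R)=\{x\in\Sigma : |x|\leq R\}.
$$
This norm is invariant under $\operatorname{Aut}(\Phi)$. The maximum is attained by a root $\alpha$ which is long in its component, and such a root has $|\alpha^\vee|=2$. Fix a closed chamber $C_0$ containing $0$. Then $C_0\subset B(1)$.

For $Y\subset\Sigma$, let $[Y]$ be the intersection of the half-spaces $\{\alpha\leq k\}$ ($\alpha\in\Phi$, $k\in\Z$) containing $Y$. A \emph{domain} is a bounded set $K=[K]$ containing a chamber. A wall \emph{crosses} $K$ if it meets the interior of $K$.

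\subsection{Charts}\label{charts}

We use the complete system of apartments. A \emph{chart} is a map $\varphi=\varphi_0\circ g$, where $g\in A$ and $\varphi_0$ is a type-preserving isomorphism of $\Sigma$ onto an apartment. The group $\Gamma$ acts on charts from the left, and $A$ acts from the right. For a domain $K$, let $\Emb(K)$ be the set of restrictions of charts to $K$. We need two standard facts (\cite[Chapters 3--5]{AB}).

\begin{enumerate}
\item[(a)] The intersection of two apartments is an intersection of half-apartments in each, and some type-preserving isomorphism between the two apartments fixes it pointwise.
\item[(b)] A map from a set of chambers of $\Sigma$ to $X$ preserving the Weyl distance extends to a type-preserving chart.
\end{enumerate}

By (a), two charts which agree on a set $Y$ containing a chamber agree on $[Y]$.

\subsection{Flat cochains}

A tuple of vertices of $X$ is \emph{flat} if it lies in an apartment. Let $\mathcal C^N$ be the Banach space of bounded, alternating, $\Gamma$-invariant real functions on flat $(N+1)$-tuples. All coboundary operators will be written $d$, and cochains carry the supremum norm.

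\begin{Lemma}\label{flat}
The cohomology of $\mathcal C^*$ is $H_b^*(\Gamma)$.
\end{Lemma}

\begin{proof}
Consider the simplicial complex whose simplices are the finite sets of vertices lying in an apartment. If $X$ is irreducible, the flatmate theorem of \cite{M2} states that its augmented real chain complex has a contracting homotopy which is $\ell^1$-bounded in each degree.

This property passes to products. Indeed, the simplicial set of flat tuples of $X_1\times X_2$ is the product of those of the factors. Both the Eilenberg--Zilber equivalence and the equivalence of ordered and oriented chains are given by maps and homotopies which are bounded in each degree.

By duality, the bounded alternating functions on flat tuples form a strong resolution of $\mathbb R$. Its terms are relatively injective $\Gamma$-modules because stabilizers are finite. Hence its invariants compute $H_b^*(\Gamma)$ (\cite[Chapter 4]{F}).
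\end{proof}

\subsection{Words}\label{words}

Let $Q$ be a finitely generated group and $\mathcal A$ a finite symmetric generating set containing $1$. Let $\mathcal S$ be the semigroup of non-empty words in the alphabet $\mathcal A$, and $\bar w\in Q$ the value of a word $w$. We fix $n\geq2$ and put
$$N=n+2r-2 .$$
Let $Z^n(Q)$ be the space of bounded, alternating, left invariant cocycles $\omega:Q^{n+1}\to\mathbb R$. It maps onto $H^n_b(Q)$. For such $\omega$ put
$$
\bar\omega(w_1,\dots,w_n)=\omega(1,\bar w_1,\bar w_1\bar w_2,\dots,\bar w_1\cdots\bar w_n)\qquad(w_i\in\mathcal S).
$$
On functions $f:\mathcal S^{n-1}\to\mathbb R$ we use the inhomogeneous coboundary
\begin{multline*}
df(w_1,\dots,w_n)=f(w_2,\dots,w_n)+\sum_{i=1}^{n-1}(-1)^if(\dots,w_iw_{i+1},\dots)\\
+(-1)^nf(w_1,\dots,w_{n-1}).
\end{multline*}

\begin{Lemma}\label{split}
If $\bar\omega=df$ with $f$ bounded, then $\omega$ is zero in $H^n_b(Q)$.
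\end{Lemma}

\begin{proof}
For means $x,y$ on $\mathcal S$, define a mean $xy$ by
$$(xy)(h)=\int\Bigl(\int h(vw)\,dy(w)\Bigr)dx(v).$$
This product is associative, and it is affine and weak-$*$ continuous in $x$. Consider families $(M_g)_{g\in Q}$ in which $M_g$ is a non-empty compact convex set of means supported on $\{w:\bar w=g\}$, and $M_gM_h\subset M_{gh}$. Taking all such means gives one family. By Zorn's lemma there is a minimal one.

Let $y\in M_1$. The sets $\{x\in M_g: xy=x\}$ are non-empty by the Markov--Kakutani theorem, and they form a family of the same kind. By minimality, $xy=x$ for all $g$, all $x\in M_g$ and all $y\in M_1$.

Fix $u\in M_1$. For $x,x'\in M_g$ and $z\in M_{g^{-1}}$ we get
$$ux=ux(zx')=u(xz)x'=ux'.$$
So $\mu_g=ux$ does not depend on $x\in M_g$. Moreover $\mu_g\mu_h=\mu_{gh}$, because $xu=x$.

Now put
$$
f'(g_1,\dots,g_{n-1})=\int\cdots\int f(w_1,\dots,w_{n-1})\,d\mu_{g_{n-1}}(w_{n-1})\cdots d\mu_{g_1}(w_1).
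$$
Integrating the identity $df=\bar\omega$ in the same way shows that $df'$ is the inhomogeneous form of $\omega$.
\end{proof}

\section{Random charts}

In this section we put a probability measure on charts modulo $\Gamma$. We show that large pieces of a random chart rarely lie in the same orbit (Proposition \ref{rare}), and then assign letters to the orbits at random.

\begin{Lemma}\label{count}
Let $K$ be a domain and $C'\not\subset K$ a chamber sharing a panel $\pi$ with a chamber $C\subset K$. Let $H$ be the wall containing $\pi$, and put $K'=[K\cup C']$.

$(1)$ The domain $K'$ depends only on $K$ and $H$. The wall $H$ does not cross $K$, and the walls crossing $K'$ are $H$ and those crossing $K$.

$(2)$ For $\iota\in\Emb(K)$, the map $\iota'\mapsto\iota'(C')$ is a bijection from the extensions of $\iota$ in $\Emb(K')$ to the chambers containing $\iota(\pi)$ other than $\iota(C)$.
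\end{Lemma}

\begin{proof}
Only one half-space bounded by a wall contains $C$ and not $C'$, and its wall is $H$. It must contain $K$, and $K'$ is the intersection of all the other such half-spaces containing $K$. This gives (1).

In (2), injectivity follows from \ref{charts}(a). For surjectivity we may assume that $\iota$ preserves types. A minimal gallery from a chamber of $K$ to $C$ stays minimal when $C'$ is appended. So sending $C'$ to any of the chambers in question preserves Weyl distances, and \ref{charts}(b) applies.
\end{proof}

\subsection{The measure}

Let $\iota\in\Emb(K)$, and let $H$ cross $K$. Let $q_\iota(H)+1$ be the number of chambers containing $\iota(\pi)$, where $\pi$ is a panel of $K$ in $H$. Lemma \ref{count}, applied to one of the two halves of $K$, shows that this does not depend on $\pi$. Thickness means that $q_\iota(H)\geq2$. Put
$$
m(\iota)=\prod_{H\text{ crossing }K}q_\iota(H)^{-1}.
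$$
Any inclusion $K\subset K'$ of domains is a succession of steps as in Lemma \ref{count}. Therefore the numbers $m(\iota')/m(\iota)$ form a probability distribution on the extensions $\iota'\in\Emb(K')$ of $\iota$.

Let $f$ be a bounded $\Gamma$-invariant function of a chart $\varphi$ which depends only on $\varphi|_K$. We put
$$
Ef=\frac1Z\sum_{\iota\in\Gamma\backslash\Emb(K)}\frac{m(\iota)}{|\Gamma_\iota|}f(\iota),
\qquad
Z=\sum_{\iota\in\Gamma\backslash\Emb(C_0)}\frac1{|\Gamma_\iota|}<\infty .
$$
By the orbit-stabilizer formula, $Ef$ is unchanged when $K$ is enlarged. Thus $E$ is independent of $K$ and $E1=1$. Since $m(\iota g)=m(\iota)$ for $g\in A$, it is invariant under $A$.

We regard $E$ as the expectation for a random chart $\varphi$ modulo $\Gamma$. To condition on $\varphi|_K$ means to fix a representative $\iota$ and to extend it with the distribution above. The conditional expectation is written $E_K$.

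Suppose that $K\subset\{\alpha\leq k\}$, and let $y$ be a vertex with $\alpha(y)\geq k+h$, where $k,h\in\Z$ and $h\geq0$. At least $h$ walls cross $[K\cup\{y\}]$ but not $K$, and the restriction of $\varphi$ to this domain is determined by $\varphi|_K$ and $\varphi(y)$. Hence, for each vertex $y'$ of $X$,
\begin{equation}\label{spread}
\operatorname{Prob}\bigl(\varphi(y)=y'\bigm|\varphi|_K\bigr)\leq2^{-h}.
\end{equation}

From now on $R$ is a large integer, and $o(\varphi)$ denotes the $\Gamma$-orbit of $\varphi|_{B(R)}$. This orbit is \emph{good} if the pointwise stabilizer of $\varphi(C_0)$ has order at most $R$. The probability that $o(\varphi)$ is good tends to $1$ as $R\to\infty$. We say that $g\in A$ \emph{leaves} a domain $K$ if
$$K\subset\{\alpha\leq\alpha(g0)\}\quad\text{for some }\alpha\in\{\pm\alpha_1,\dots,\pm\alpha_r\}.$$
Put $\varepsilon_R=R\,2^{-\sqrt R/2}$.

\begin{Proposition}\label{rare}
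The following hold for all large $R$.

$(1)$ For every $g\in A\setminus\{1\}$, the probability that $o(\varphi)$ is good and equal to $o(\varphi g)$ is at most $\varepsilon_R$.

$(2)$ If $g$ leaves $K$ and $o$ is a good orbit, then the probability that $o(\varphi g)=o$, conditional on $\varphi|_K$, is at most $\varepsilon_R$.
\end{Proposition}

\begin{proof}
(1) On the event in question, $\varphi g=\gamma\varphi$ on $B(R)$ for some $\gamma\in\Gamma$. Put $s=\lceil\sqrt R\rceil$. We shall find a domain $K\supset C_0\cup gC_0$ and a vertex $y$ such that \eqref{spread} holds with $h=s-1$, and such that $\varphi(y)$ is determined by $\gamma$ and $\varphi|_K$. Given $\varphi|_K$, goodness leaves at most $R$ candidates for $\gamma$, so this will suffice.

Suppose that $|g0|\geq s$. Take $\alpha$ with $\alpha(g0)=|g0|$ and $|\alpha^\vee|=2$, and put
$$K=[B(R)\cup gC_0],\qquad y=g0+\lfloor R/2\rfloor\alpha^\vee\in gB(R).$$
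Then $\alpha\leq\max(R,|g0|+1)$ on $K$, while $\alpha(y)\geq|g0|+R-1$. Also $\varphi(y)=\gamma\varphi(g^{-1}y)$.

Suppose that $|g0|<s$ and that the linear part $w$ of $g$ is not $1$. Some root $\alpha$ differs from $\alpha\circ w$. As $\Phi$ is reduced, there is $u\in\Lambda$, depending only on $w$, with $\alpha(u)\leq0<\alpha(wu)$. Put
$$k=\lfloor R/|u|\rfloor,\qquad K=[C_0\cup gC_0\cup\{ku\}],\qquad y=g(ku).$$
Then $\alpha\leq s$ on $K$, $\alpha(y)\geq k-s$, and $\varphi(y)=\gamma\varphi(ku)$.

Finally, suppose that $g$ is the translation by $u$, with $0<|u|<s$. Put $k=\lfloor R/|u|\rfloor$, $K=[C_0\cup gC_0]$ and $y=ku$. Then $K\subset B(s)$, $|y|\geq R-s$, and $\varphi(y)=\gamma^k\varphi(0)$.

(2) Let $\alpha=\pm\alpha_i$ be as in the definition of leaving. Condition further on the restriction of $\varphi$ to $[K\cup gC_0]$, a domain on which $\alpha\leq\alpha(g0)+1$. At most $R$ members of $o$ agree with $\varphi g$ on $C_0$. Each of them prescribes the value of $\varphi$ at the vertex $g0\pm\lfloor R/|\varpi_i|\rfloor\varpi_i$ of $gB(R)$. Now apply \eqref{spread}.
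\end{proof}

\subsection{Codes}

A \emph{code} is a map
$$\theta:\Gamma\backslash\Emb(B(R))\to\mathcal A\sqcup\{*\}.$$
The symbol $*$ is a blank, to be distinguished from the letter $1$. We write $\theta(\varphi)$ for $\theta(o(\varphi))$.

Put $\beta=R^{-r-1}$. We choose $\theta$ at random, independently of $\varphi$. Independently of the other orbits, each good orbit receives each letter with probability $\beta$, and is blank otherwise. Orbits which are not good are blank. Let $\EE$ be the expectation over both $\theta$ and $\varphi$; the operators $E$ and $E_K$ keep $\theta$ fixed. For $a\in\mathcal A$, let $\chi_a(\varphi)$ be $\beta^{-1}$ if $\theta(\varphi)=a$, and $0$ otherwise.

\begin{Proposition}\label{hash}
Fix $a_1,\dots,a_\ell\in\mathcal A$. For distinct $g_1,\dots,g_\ell\in A$, put $\psi(\varphi)=\prod_k\chi_{a_k}(\varphi g_k)$. The following estimates hold as $R\to\infty$, uniformly in the $g_k$, in $K$ and in the $u_j$.

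$(1)$ $\EE\psi=1+o(1)$.

$(2)$ Let $K$ be a domain such that each $g_k$ either satisfies $g_kB(R)\subset K$ or leaves $K$. Let $\psi_K$ be the product of the factors of the first kind. Then $\EE|E_K\psi-\psi_K|=o(1)$. In particular $\EE|E\psi-1|=o(1)$.

$(3)$ Let $L=2^R$, and let $u_1,\dots,u_L\in A$ be such that the $L\ell$ elements $u_jg_k$ are distinct. Then $\EE\bigl|L^{-1}\sum_j\psi(\varphi u_j)-1\bigr|=o(1)$.
\end{Proposition}

\begin{proof}
Let $o_1,\dots,o_p$ be random orbits, jointly independent of $\theta$, each distributed like $o(\varphi)$. Assume that any two are good and equal with probability at most $\varepsilon_R$. Consider a product $\prod_i\chi_{b_i}(o_i)$ with $b_i\in\mathcal A$. Its average over $\theta$ is $1$ if the $o_i$ are good and distinct, is $0$ if one of them is not good, and never exceeds $\beta^{-p}$. Since $\beta^{-p}\varepsilon_R\to0$ for fixed $p$, we have
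\begin{equation}\label{moment}
\EE\prod_i\chi_{b_i}(o_i)=1+o(1).
\end{equation}
Together with Proposition \ref{rare}(1) and $A$-invariance, this gives (1).

In the same way, $\EE[\psi(\varphi u_j)\psi(\varphi u_{j'})]=1+o(1)$ for $j\neq j'$. So the expression in (3) has second moment at most $o(1)+\beta^{-2\ell}/L=o(1)$.

For (2), write $\psi=\psi_K\psi'$, so that $E_K\psi=\psi_KE_K\psi'$. Let $\varphi$ and $\varphi'$ be two independent extensions of $\varphi|_K$. Then
$$
\EE\bigl[\psi_K(E_K\psi'-1)^2\bigr]=\EE[\psi(\varphi)\psi'(\varphi')]-2\EE\psi+\EE\psi_K .
$$
All three expectations on the right are $1+o(1)$ by \eqref{moment}. In the first one, a coincidence between an orbit coming from $\varphi$ and one coming from $\varphi'$ is controlled by Proposition \ref{rare}(2), applied to $\varphi'$ with $\varphi$ fixed. The Cauchy--Schwarz inequality with weight $\psi_K$ gives the first assertion of (2). For the second, take a domain which every $g_k$ leaves.
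\end{proof}

\section{Construction of cocycles}

Fix $\omega\in Z^n(Q)$, an integer $R$ and an arbitrary code $\theta$. In this section we build from them a cocycle in $\mathcal C^N$ whose norm is bounded independently of $R$ and $\theta$.

\subsection{Cocycles on the integers}

Let $I\subset\Z$ be an interval, possibly infinite. Suppose that a letter $a_k$ is given whenever $k-1,k\in I$. Choose $h_k\in Q$ ($k\in I$) with $h_k=h_{k-1}a_k$. For $j\leq j'$ in $I$ and $\mathbf k=(k_0,\dots,k_n)\in\Z^{n+1}$, put
$$
\omega^{j,j'}(\mathbf k)=\omega(h_{p(k_0)},\dots,h_{p(k_n)}),
$$
where $p$ is the nearest point projection of $\Z$ onto $[j,j']$. This is an alternating cocycle depending only on $a_{j+1},\dots,a_{j'}$. It is zero if $j'-j\leq1$, because $n\geq2$. We put $\omega^{j,j'}=0$ for $j>j'$, and
$$
\xi^{j,j'}=\omega^{j,j'}-\omega^{j+1,j'}-\omega^{j,j'-1}+\omega^{j+1,j'-1}\qquad(j,j'\in I).
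$$
For $j'-j\geq2$, let $s^{j,j'}:\Z\to\Z$ send $j$ to $j+1$, send $j'$ to $j'-1$, and fix all other integers. Put
$$
\eta^{j,j'}(\mathbf k)=\xi^{j,j'}(s^{j,j'}\mathbf k),\qquad
\eta_I=\sum_{j,j'\in I,\ j'-j\geq2}\eta^{j,j'} .
$$
Each $\eta^{j,j'}$ is an alternating cocycle. By (1) below, the sum is finite at each $\mathbf k$.

\begin{Lemma}\label{line}
$(1)$ $\eta^{j,j'}(\mathbf k)=0$ unless $\min k_i<j$ and $\max k_i>j'$.

$(2)$ $\|\eta_I\|\leq4(2n+3)^2\|\omega\|$, and $\eta_I(\mathbf k)=0$ unless some $k_i$ lies in $I$.

$(3)$ Suppose that $I$ is finite, that all $k_i$ lie in $I$, and that the letters $a_{k_i}$ and $a_{k_i+1}$ equal $1$ whenever they are defined. Then $\eta_I(\mathbf k)=\omega(h_{k_0},\dots,h_{k_n})$.
\end{Lemma}

\begin{proof}
The four terms of $\xi^{j,j'}$ cancel in pairs on a tuple whose entries are all $>j$, or all $<j'$. This gives (1).

For (2) we may assume that $I$ is finite. Divide $I$ into at most $2n+3$ intervals, each of which is a singleton $\{k_i\}$ or contains no $k_i$. When $j$ runs over one of them and $j'$ over one of them, the tuple $\mathbf k'=s^{j,j'}\mathbf k$ does not change. The pairs with $j'-j\leq1$ may be added to the sum, since $\xi^{j,j'}=0$ for them. The sum of $\xi^{j,j'}(\mathbf k')$ over such a rectangle telescopes to four terms. This gives the bound. If no $k_i$ lies in $I$, every projected tuple has at most two distinct entries, so all terms vanish.

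In (3), if $j$ or $j'$ is one of the $k_i$, then $h_j=h_{j+1}$ or $h_{j'-1}=h_{j'}$ respectively, and $\xi^{j,j'}=0$. Otherwise $s^{j,j'}\mathbf k=\mathbf k$. Hence
$$\eta_I(\mathbf k)=\sum_{j,j'\in I}\xi^{j,j'}(\mathbf k)=\omega^{\min I,\max I}(\mathbf k),$$
as required.
\end{proof}

\subsection{A partition of the apartment}

Let $\Phi_i$ be the set of positive roots which are combinations of $\alpha_1,\dots,\alpha_i$ with a non-zero coefficient of $\alpha_i$. Put $P_0=\Sigma$. For $1\leq i<r$, define
\begin{align*}
P_i^\pm&=\{x\in P_{i-1}:\ \pm\alpha(x)\geq2R\text{ for all }\alpha\in\Phi_i\},\\
P_i&=P_{i-1}\setminus(P_i^+\cup P_i^-).
\end{align*}
The $2r-2$ sets $P_i^\pm$ and the \emph{tube} $P=P_{r-1}$ partition $\Sigma$. They are invariant under translation along $\varpi_r$.

If $x\in P_i$, there are $\alpha,\alpha'\in\Phi_i$ with $\alpha(x)<2R$ and $\alpha'(x)>-2R$. By induction on $i$, it follows that $\alpha_1,\dots,\alpha_i$ are $O(R)$ on $P_i$. So there is a positive integer $M$, depending only on $\Phi$, such that
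\begin{equation}\label{tube}
|x-\alpha_r(x)\varpi_r|\leq MR\qquad(x\in P).
\end{equation}
Put
$$D=2(M+2)R,\qquad M'=M+2(M+2)|\varpi_r|,\qquad \kappa(x)=\lfloor\alpha_r(x)/D\rfloor,$$
and let $t\in A$ be the translation by $D\varpi_r$. A point $x\in P$ is within distance $M'R$ of both $t^{\kappa(x)}0$ and $t^{\kappa(x)+1}0$.

For an alternating $n$-cochain $\eta$ on $\Z$, define an alternating $N$-cochain $\eta^\sharp$ on the vertices of $\Sigma$ by
$$
\eta^\sharp(y_0,\dots,y_n,x_{r-1}^+,x_{r-1}^-,\dots,x_1^+,x_1^-)=\eta(\kappa(y_0),\dots,\kappa(y_n))
$$
for $y_j\in P$ and $x_i^\pm\in P_i^\pm$, and by $0$ on tuples which are not permutations of these.

\begin{Lemma}\label{sharp}
$(1)$ If $\eta$ is a cocycle, so is $\eta^\sharp$.

$(2)$ If $(\eta^{j,j'})^\sharp(\mathbf x)\neq0$, then $[\mathbf x]$ contains $t^kB(2R)$ for all $j<k\leq j'$.
\end{Lemma}

\begin{proof}
(1) Evaluate $d\eta^\sharp$ on $N+2$ points. If each $P_i^\pm$ contains exactly one of them, we get a value of $\pm d\eta$. If one of these sets contains two points and the others contain one each, we get two terms which cancel. In all other cases every term is zero.

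(2) For each root $\alpha$, we must find a point of $\mathbf x$ at which $\alpha$ is at least its maximum on these balls. If $\pm\alpha\in\Phi_i$ with $i<r$, then $\alpha\leq2R$ on the balls, and the point in $P_i^\pm$ will do.

Let $\alpha\in\Phi_r$, so that $\alpha(\varpi_r)\geq1$. By Lemma \ref{line}(1), $\mathbf x$ has points $y,y'\in P$ with $\alpha_r(y)<jD$ and $\alpha_r(y')\geq(j'+1)D$. Since $D-MR\geq2R$, \eqref{tube} gives
$$
\alpha(y')\geq\alpha(t^{j'}0)+2R,\qquad \alpha(y)\leq\alpha(t^{j+1}0)-2R .
$$
So $y'$ serves for $\alpha$, and $y$ serves for $-\alpha$.
\end{proof}

\subsection{Runs}

Let $\varphi$ be a chart. Call $g\in A$ \emph{marked} if $\theta(\varphi g)\neq *$, and $\theta(\varphi g')=*$ for all $g'\neq g$ with $|g'0-g0|\leq R$. Whether $g$ is marked, and its letter $\theta(\varphi g)$, depend only on the restriction of $\varphi$ to $gB(2R)$. Distinct marked elements $g,g'$ satisfy $|g0-g'0|>R$.

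A \emph{run} is a maximal non-empty set of marked elements of the form $\{gt^k: k-1,k\in I\}$, with $I$ an interval. It carries the letters $a_k=\theta(\varphi gt^k)$, and hence a cocycle $\eta_I$. For a tuple $\mathbf x$ of $N+1$ vertices of $\Sigma$, put
\begin{equation}\label{sum}
c_\varphi(\mathbf x)=\sum_{\text{runs}}\eta_I^\sharp(g^{-1}\mathbf x).
\end{equation}
A term does not depend on the choice of $g$ in $g\langle t\rangle$, since $\kappa(tx)=\kappa(x)+1$. By Lemma \ref{line}(2), it is zero unless the run contains an element $g'$ such that $g'0$ is within $M'R$ of a point of $\mathbf x$.

\begin{Proposition}\label{cocycle}
There is a cocycle $c(\omega)\in\mathcal C^N$ with $c(\omega)(\varphi\mathbf x)=c_\varphi(\mathbf x)$ for all $\varphi$ and $\mathbf x$. It is linear in $\omega$, and $\|c(\omega)\|\leq C\|\omega\|$ with $C$ depending only on $\Phi$ and $n$.
\end{Proposition}

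\begin{proof}
A ball of radius $M'R$ contains at most $(2M'+1)^r$ points at mutual distance greater than $R$. So \eqref{sum} has at most $(N+1)(2M'+1)^r$ non-zero terms, and Lemma \ref{line}(2) gives the bound. By Lemma \ref{sharp}(1), $c_\varphi$ is an alternating cocycle. Clearly
$$c_{\gamma\varphi}=c_\varphi\quad(\gamma\in\Gamma),\qquad c_{\varphi g}(g^{-1}\mathbf x)=c_\varphi(\mathbf x)\quad(g\in A).$$

It remains to show that $c_\varphi(\mathbf x)$ depends only on the tuple $\varphi\mathbf x$. By the last identity and \ref{charts}(a), it is enough to show that it depends only on $\mathbf x$ and $\varphi|_{[\mathbf x]}$. Expanding the $\eta_I$, we have
$$
c_\varphi(\mathbf x)=\sum_{(g,j)}(\eta^{0,j})^\sharp(g^{-1}\mathbf x).
$$
Here $(g,j)$ runs over the pairs with $g\in A$ and $j\geq2$ such that $gt,\dots,gt^j$ are marked, and $\eta^{0,j}$ is formed with their letters. By Lemma \ref{sharp}(2), whatever the letters are, a pair can contribute only if $gt^kB(2R)\subset[\mathbf x]$ for $1\leq k\leq j$. For such a pair, the markings and the letters are determined by $\varphi|_{[\mathbf x]}$.
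\end{proof}

\section{The main theorem}

In this section we recover $\omega$ from $c(\omega)$ by averaging over random charts. The averaging commutes with coboundaries in the limit $R\to\infty$ (Proposition \ref{inverse}), and the main theorem follows from this.

\subsection{Test chains}

We use chains of ordered simplices with vertices in $\Lambda$. Let $\times$ be the shuffle product followed by addition in $\Lambda$. Thus $(x_0,\dots,x_p)\times(y_0,\dots,y_q)$ is the signed sum, over monotone lattice paths from $(0,0)$ to $(p,q)$, of the simplices with successive vertices $x_i+y_j$. This product is associative and satisfies the Leibniz rule.

With $L=2^R$, put
$$
\tau_i=\frac1L\sum_{j=1}^L\bigl(0,\ (j+2L)\varpi_i,\ (j-2L)\varpi_i\bigr),
\qquad \tau=\tau_{r-1}\times\dots\times\tau_1 .
$$
If $r=1$, then $\tau$ is the vertex $0$. Put $z_k=(k+\frac12)D\varpi_r$ and
$$
\sigma(k_0,\dots,k_p)=(z_{k_0},\dots,z_{k_p})\times\tau .
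$$
For $p\leq n$, this chain has $\ell^1$-norm at most $N!$.

\begin{Lemma}\label{pair}
For every alternating $n$-cochain $\eta$ on $\Z$, we have $\eta^\sharp(\sigma(\mathbf k))=\eta(\mathbf k)$.
\end{Lemma}

\begin{proof}
Let $x$ be a vertex of the chain. If $\alpha_i(x)=0$ for all $i<r$, then $x\in P$. Otherwise, let $i$ be the first index with $\alpha_i(x)\neq0$. Then $|\alpha_i(x)|\geq L\geq2R$, so $x$ lies in $P_i^+$ or $P_i^-$ according to the sign of $\alpha_i(x)$.

Fix one summand of each $\tau_i$. A lattice path contributes only if it has exactly one vertex in each $P_i^\pm$. Once it has made a step in the factor $\tau_i$, a step in the first factor or in a factor $\tau_{i'}$ with $i'>i$ would give two consecutive vertices in one of these sets. So the path must traverse the factors one after another, in the order in which they are written. This path has sign $+1$ and contributes $\eta(\mathbf k)$.
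\end{proof}

\subsection{The averaging map}

Let $\mathbf w=(w_1,\dots,w_p)\in\mathcal S^p$, where $p=n-1$ or $n$. Replace each letter $a$ of the word $w_1\cdots w_p$ by the three letters $1,a,1$. Call the resulting sequence $a_1,\dots,a_\ell$. Let $k_i$ be three times the length of $w_1\cdots w_i$, so that $0=k_0<\dots<k_p=\ell$. For a code $\theta$ and $b\in\mathcal C^{p+2r-2}$, put
$$
\psi(\varphi)=\prod_{k=1}^\ell\chi_{a_k}(\varphi t^k),\qquad
Tb(\mathbf w)=E\bigl[(\psi(\varphi)-1)\,b(\varphi\,\sigma(k_0,\dots,k_p))\bigr].
$$

\begin{Proposition}\label{inverse}
One can choose a code for each large $R$ so that, for each fixed tuple $\mathbf w$ of the appropriate length, the following hold as $R\to\infty$, uniformly in $b\in\mathcal C^{N-1}$ and $\omega\in Z^n(Q)$.

$(1)$ $|Tb(\mathbf w)|\leq(2+o(1))\,N!\,\|b\|$.

$(2)$ $|T(db)(\mathbf w)-d(Tb)(\mathbf w)|\leq o(1)\|b\|$.

$(3)$ $|T(c(\omega))(\mathbf w)-\bar\omega(\mathbf w)|\leq o(1)\|\omega\|$.
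\end{Proposition}

\begin{proof}
Call a non-negative function of $R$ and $\theta$ \emph{negligible} if its average over $\theta$ tends to $0$. We shall bound each of the error factors by a negligible function which does not involve $b$ or $\omega$. This is enough. Indeed, there are countably many tuples $\mathbf w$, hence countably many such functions $e_1,e_2,\dots$. The sum $\sum_i2^{-i}\min(1,e_i)$ is negligible, and for each $R$ we choose a code at which it does not exceed its average.

(1) We have $|Tb(\mathbf w)|\leq(E\psi+1)N!\,\|b\|$, and $|E\psi-1|$ is negligible by Proposition \ref{hash}(2).

(2) Let $\mathbf w\in\mathcal S^n$ and $\mathbf z=(z_{k_0},\dots,z_{k_n})$. Then
$$
T(db)(\mathbf w)=E\bigl[(\psi-1)\,b\bigl(\varphi(\partial\mathbf z\times\tau+(-1)^n\mathbf z\times\partial\tau)\bigr)\bigr].
$$

The chain $\mathbf z\times\partial\tau$ is a signed sum of $3(r-1)$ chains, in each of which one factor $\tau_i$ is replaced by one of its three averaged edges. Consider an edge containing $0$. The corresponding chain lies in a domain $K$ contained in $\{\alpha_i\geq0\}$ or in $\{\alpha_i\leq0\}$, and the value of $b$ on its image depends only on $\varphi|_K$. Every $t^k$ leaves $K$, because $\alpha_i(t^k0)=0$. The contribution is at most
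$$N!\,\|b\|\,E|E_K\psi-1|,$$
and the last factor is negligible by Proposition \ref{hash}(2).

For the third edge, the chain is the average of the translates of one fixed chain by the vectors $j\varpi_i$, $1\leq j\leq L$. Let $u_j$ be the translation by $-j\varpi_i$. By $A$-invariance of $E$, the contribution is at most
$$
N!\,\|b\|\,E\Bigl|L^{-1}\sum_j\psi(\varphi u_j)-1\Bigr| .
$$
The last factor is negligible by Proposition \ref{hash}(3).

Now consider $\partial\mathbf z\times\tau$. For $0<i<n$, the face omitting $z_{k_i}$ gives exactly $Tb(\dots,w_iw_{i+1},\dots)$. The face omitting $z_{k_0}$ lies in the slab
$$\alpha_r(z_{k_1})\leq\alpha_r\leq\alpha_r(z_{k_n}).$$
Let $K$ be the intersection of this slab with a sufficiently large ball. Then $t^kB(R)\subset K$ for $k_1<k\leq\ell$, while $t^k$ leaves $K$ for $k\leq k_1$. By Proposition \ref{hash}(2), we may replace $\psi$ by $\prod_{k>k_1}\chi_{a_k}(\varphi t^k)$ at the cost of a negligible multiple of $\|b\|$. After translation by $t^{k_1}$, the result is $Tb(w_2,\dots,w_n)$. In the same way, the last face gives $Tb(w_1,\dots,w_{n-1})$ up to a negligible multiple of $\|b\|$. This proves (2).

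(3) For a simplex $\mathbf x$ of $\sigma(\mathbf k)$, let $A_{\mathbf x}$ be the set of $g\in A$ such that $g0$ is within $M'R$ of a vertex of $\mathbf x$ or of one of the points $t0,\dots,t^\ell0$. It has $O(R^r)$ elements, uniformly in $\mathbf x$.

If $\theta(\varphi g)=*$ for all $g\in A_{\mathbf x}$, then $c_\varphi(\mathbf x)=0$. The probability that this condition fails, over $\theta$ and $\varphi$, is $O(R^r\beta)=o(1)$. By Proposition \ref{cocycle}, the term $-1$ of $\psi-1$ therefore contributes a negligible multiple of $\|\omega\|$.

Let $F_{\mathbf x}$ be the event that $\theta(\varphi g)\neq*$ for some $g\in A_{\mathbf x}\setminus\{t,\dots,t^\ell\}$. By Proposition \ref{hash}(1), with $\ell+1$ factors,
$$
\EE[\psi\,1_{F_{\mathbf x}}]\leq\beta\sum_{g\in A_{\mathbf x}\setminus\{t,\dots,t^\ell\}}\ \sum_{a\in\mathcal A}\EE[\psi(\varphi)\chi_a(\varphi g)]=O(R^r\beta)=o(1).
$$
Suppose that $\psi(\varphi)\neq0$ and that $F_{\mathbf x}$ does not occur. Since $R<|t0|\leq M'R$, the elements $t,\dots,t^\ell$ are marked, while $1$ and $t^{\ell+1}$ are not. So the former make up a run with letters $a_1,\dots,a_\ell$. No other run meets $A_{\mathbf x}$, and hence
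$$c_\varphi(\mathbf x)=\eta_{[0,\ell]}^\sharp(\mathbf x).$$
Both sides are always $O(\|\omega\|)$, and $\sigma(\mathbf k)$ has norm at most $N!$. Summing over $\mathbf x$, we find that $T(c(\omega))(\mathbf w)$ differs from $E\psi\cdot\eta_{[0,\ell]}^\sharp(\sigma(\mathbf k))$ by a negligible multiple of $\|\omega\|$. By Lemmas \ref{pair} and \ref{line}(3),
$$\eta_{[0,\ell]}^\sharp(\sigma(\mathbf k))=\eta_{[0,\ell]}(\mathbf k)=\bar\omega(\mathbf w).$$
As $|E\psi-1|$ is negligible, (3) follows.
\end{proof}

\begin{Theorem}\label{main}
Let $\Gamma$ be a lattice on a thick, locally finite Euclidean building of dimension $r\geq1$. Then $H_b^N(\Gamma)$ is infinite dimensional for every $N\geq2r$.
\end{Theorem}

\begin{proof}
Put $n=N-2r+2\geq2$, and suppose that $H_b^N(\Gamma)$ has finite dimension $\nu$. By Lemma \ref{flat}, $d\mathcal C^{N-1}$ has finite codimension in the Banach space of cocycles. Being the range of a bounded operator, it is then closed. By the open mapping theorem, there is a constant $C'$ such that every coboundary $c\in\mathcal C^N$ has a primitive of norm at most $C'\|c\|$.

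The fundamental group of a closed oriented hyperbolic $n$-manifold has non-zero $H_b^n$, by the theorem of Gromov and Thurston (\cite[\S1.2]{G}). Let $Q$ be the free product of $\nu+1$ copies of such a group. The retractions onto the factors show that $\dim H_b^n(Q)\geq\nu+1$. Choose a subspace $V\subset Z^n(Q)$ of dimension $\nu+1$ which injects into $H^n_b(Q)$.

Take codes as in Proposition \ref{inverse}. For each large $R$, the linear map $V\to H^N_b(\Gamma)$ induced by $c$ has a kernel. So there are $\omega_R\in V$ and $b_R\in\mathcal C^{N-1}$ with
$$
\|\omega_R\|=1,\qquad c(\omega_R)=db_R,\qquad\|b_R\|\leq CC',
$$
where $C$ is the constant of Proposition \ref{cocycle}.

Pass to a subsequence along which $\omega_R$ converges to some $\omega\in V$ of norm $1$, and $Tb_R$ converges pointwise on the countable set $\mathcal S^{n-1}$ to a function $f$. By Proposition \ref{inverse}(1), this is possible and $f$ is bounded. By (2) and (3) of the same proposition, $df=\bar\omega$. Lemma \ref{split} now shows that $\omega$ is zero in $H_b^n(Q)$, contrary to the choice of $V$.
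\end{proof}

\section{Examples}

We apply the theorem to two families of lattices. In both, the classes obtained map to zero in ordinary cohomology, since their degree exceeds $\dim X$.

\subsection{Simple lattices in dimension two}

Titz Mite and Witzel \cite{TW} constructed uniform lattices on exotic buildings of type $\widetilde C_2$ which are simple and have property (T). Their simplicity rests on the normal subgroup theorem of \cite{LW}. By Theorem \ref{main}, these groups have infinite dimensional $H_b^N$ for every $N\geq4$. The same holds for every lattice on a thick, locally finite building of type $\widetilde A_2$ or $\widetilde G_2$, and for the simple lattices of Burger and Mozes \cite{BM} on products of two trees.

\subsection{$S$-arithmetic groups}

Let $\Gamma$ and $r$ be as in Monod's vanishing theorem, with $r\geq1$. By reduction theory, $\Gamma$ is a lattice on the product of the Bruhat--Tits buildings at the isotropic places in $S$. This product is thick, locally finite and of dimension $r$. The two theorems together give
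$$
\dim H_b^N(\Gamma)=\begin{cases}0&(0<N<2r),\\ \infty&(N\geq2r).\end{cases}
$$
For instance, let $d\geq5$, and let $p\equiv1\pmod4$ be a prime. For the sum of $d$ squares, the group $\mathrm{SO}_d(\Z[1/p])$ has non-zero bounded cohomology in a positive degree $N$ exactly when $N\geq2\lfloor d/2\rfloor$.

\end{document}
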